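# The Jantzen conjecture for Weyl modules in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Jantzen conjecture for Weyl modules of a simple algebraic group, in every type, for all restricted highest weights and all large $p$. In the whole Jantzen region it holds outside a proportion $O(1/p)$ of the weights. This is sharp: for $SL_4$ and every $p\ge 11$, that region contains Weyl modules with a non-semisimple Jantzen layer. The main tool is a geometric model for tilting modules over the $p$-adic integers in which $p$ becomes the equivariant parameter of loop rotation.

## 1. Introduction

### The problem

Let $G$ be a split simple simply connected group of rank $r$. It has root system $\Phi$, Coxeter number $h$, highest coroot $\theta^\vee$ and $N$ positive roots. Let $\mathcal O$ be a finite unramified extension of $\mathbb Z_p$, with residue field $k$ and fraction field $K$. The results do not depend on this choice.

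Write $\Delta(\lambda),\nabla(\lambda),T(\lambda)$ for the Weyl, induced and indecomposable tilting modules over $\mathcal O$. A subscript $k$ denotes reduction modulo $p$, and $L(\lambda)$ is the simple head of $\Delta_k(\lambda)$. Let $\varphi$ generate $\operatorname{Hom}(\Delta(\lambda),\nabla(\lambda))$. The *Jantzen filtration* $J^i\Delta_k(\lambda)$ is the image of $\varphi^{-1}(p^i\nabla(\lambda))$. Put
$$j_{\lambda,\mu}(v)=\sum_i\,[J^i\Delta_k(\lambda)/J^{i+1}\Delta_k(\lambda):L(\mu)]\,v^i .$$
We also use Andersen's pairing [A3]
$$\operatorname{Hom}(\Delta(\lambda),T(\mu))\times\operatorname{Hom}(T(\mu),\nabla(\lambda))\to\mathcal O\varphi .\tag{1.1}$$
If its elementary divisors are $p^{e_1},p^{e_2},\dots$, put $a_{\lambda,\mu}(v)=\sum_i v^{e_i}$.

Let $W=W_f\ltimes\mathbb Z\Phi$ act by the $p$-dilated dot action, with fundamental alcove $C$. Let $W^+$ be the set of $x$ that are minimal in $W_fx$; it indexes the dominant alcoves. Let $m_{x,y}$ and $n_{x,y}$ be the spherical and antispherical Kazhdan–Lusztig polynomials, normalised as in [So1]. Define the inverse polynomials $d_{x,y}$ by
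$$\sum_z(-1)^{\ell(z)+\ell(y)}d_{z,y}\,m_{z,x}=\delta_{x,y}.$$
All exponents in $d_{x,y}$ are congruent to $\ell(x)-\ell(y)$ modulo $2$.

Suppose $p\ge h$. Write a dominant weight as $\lambda=x\cdot\lambda_0$, with $\lambda_0\in\overline C$ and $\lambda$ in the upper closure of $x\cdot C$. By the *Jantzen conjecture for $\lambda$* we mean the following statements.

* **(J1)** Every layer $J^i/J^{i+1}$ of $\Delta_k(\lambda)$ is semisimple.
* **(J2)** $j_{\lambda,\,y\cdot\lambda_0}=d_{x,y}$ for all $y\in W^+$ such that $y\cdot\lambda_0$ lies in the upper closure of $y\cdot C$.
* **(J3)** If $\lambda$ is regular, then $J^i=\operatorname{rad}^i$. Moreover, if $s$ is a simple reflection with $x<xs\in W^+$, every nonzero map $f:\Delta_k(\lambda)\to\Delta_k(xs\cdot\lambda_0)$ satisfies $f(J^i)=\operatorname{im}f\cap J^{i+1}$.

The natural range is the *Jantzen region* $\langle\lambda+\rho,\theta^\vee\rangle\le p(p-h+2)$, where Lusztig's character formula holds for large $p$.

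### Previous results

For Verma modules, Jantzen's conjectures were proved by Beilinson and Bernstein [BB]. Andersen [A1] carried the conjecture over to Weyl modules and showed that it implies Lusztig's conjecture. The best general results I know of are these.

* Jantzen's sum formula [Ja, II.8.19] computes $j'_{\lambda,\mu}(1)$ from the decomposition numbers.
* Lusztig's formula gives (J2) at $v=1$ for large $p$. This is due to Andersen–Jantzen–Soergel [AJS], together with work of Kazhdan–Lusztig, Lusztig and Kashiwara–Tanisaki. Williamson [W2] showed that $p\ge h$ is not enough.
* Parshall and Scott [PS] showed that the *radical* layers of regular Weyl modules are given by the $d_{x,y}$, under restrictions on $p$ and the weights.
* Riche and Williamson [RW2] described tilting modules over $k$ geometrically, for all $p$.
* Shan [Sh] proved the analogue of (J2) for $v$-Schur algebras over $\mathbb C$.

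These results do not determine the Jantzen layers in characteristic $p$. Even for quantum groups, semisimplicity of the layers in general is recorded as open in [BF].

### New results

**Theorem A.**

1. For every $M$ there is $p_0(\Phi,M)$ such that (J1)–(J3) hold whenever $p\ge p_0$ and $\langle\lambda+\rho,\theta^\vee\rangle\le Mp$. In particular, taking $M=h-1$, they hold for all restricted weights.
2. The proportion of weights in the Jantzen region for which one of (J1)–(J3) fails is $O(1/p)$. The implied constant depends only on $\Phi$.
3. For $G=SL_4$ and every $p\ge11$, both (J1) and (J2) fail for some regular weights in the Jantzen region. These weights form a proportion at least $c/p$ of the region, for an absolute constant $c>0$.

**Theorem B.**

1. For every $p$ and all $\lambda,\mu$, the pairing (1.1) is the specialisation at $\hbar=p$ of the local pairing of a loop-equivariant parity sheaf (Theorem 3.1). For $p\ge 2h-2$ this determines every $j_{\lambda,\mu}$ (Proposition 2.2).
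2. The equalities $a_{x\cdot0,\,y\cdot0}=n_{x,y}$, for all $x\in W^+$, hold for each fixed $y$ when $p$ is large. They also hold for all but $O(p^{r-1})$ of the $y$ with $y\cdot 0$ in the Jantzen region.

We give no explicit value of $p_0$. For singular weights we do not claim that the Jantzen and radical filtrations agree.

### Method

The key idea is Shan's [Sh]. The Jantzen filtration is an invariant of a highest weight category *over a discrete valuation ring*. It can therefore be transported to a model in which the uniformiser is a geometric parameter, and computed there by purity. Here the uniformiser is $p$ itself.

To build the model we refine the Smith–Treumann argument of [RW2] integrally. The use of hard Lefschetz for Andersen's pairing follows Soergel [So2]. Other comparisons of the Jantzen and Andersen filtrations appear in [Kü, Gr]. The counterexample was suggested by Williamson's example of a bad non-dominant deformation direction for $\mathfrak{sl}_4$ [W1].

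## 2. Two algebraic reductions

For a map $\varphi:M\to M'$, put $J^i(\varphi)=(\varphi^{-1}(p^iM')+pM)/pM$. This is built from $\varphi$ and $p$ by kernels, images and sums. Hence, as in [Sh, §1.5],
$$F(J^i(\varphi))=J^i(F\varphi)\quad\text{for every exact $\mathcal O$-linear functor }F.\tag{2.1}$$

**Lemma 2.1.** Let $p\ge h$ and write $\lambda=x\cdot\lambda_0$ as above. Translation from $0$ to $\lambda_0$ sends $J^i\Delta_k(x\cdot0)$ to $J^i\Delta_k(\lambda)$. Consequently each of (J1)–(J3) for $x\cdot0$ implies the same statement for $\lambda$, and conversely if $\lambda$ is regular.

*Proof.* Translation is defined over $\mathcal O$, since block idempotents lift. It sends $\Delta(x\cdot0),\nabla(x\cdot0)$ to $\Delta(\lambda),\nabla(\lambda)$. It sends $L(y\cdot0)$ to $L(y\cdot\lambda_0)$ if $y\cdot\lambda_0$ is in the upper closure of $y\cdot C$, and to zero otherwise [Ja, II.7.11, II.7.15].

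In particular it does not kill $L(x\cdot0)$. The translate of $\varphi$ is therefore nonzero modulo $p$, so it is a generator. Apply (2.1). For regular $\lambda_0$, translation is an equivalence. ∎

Let $q>1$ be a power of $p$, and put
$$\Omega_q=\{\nu\text{ dominant}:\langle\nu,\theta^\vee\rangle<q(p-h+2)\}.$$
The set $\Omega_p$ contains the Jantzen region. For $\mu=\mu_0+q\mu_1$ with $\mu_0$ $q$-restricted, put
$$\sigma=(q-1)\rho+q\mu_1,\qquad\hat\mu=\sigma+(q-1)\rho+w_0\mu_0 .$$

**Proposition 2.2.** Let $p\ge2h-2$ and $\lambda,\mu\in\Omega_q$.

1. The functor $\operatorname{Hom}(T(\hat\mu),-)$ is exact on finitely generated modules whose dominant weights lie in $\Omega_q$. It sends $L(\mu)$ to $k$ and all other simple modules to $0$.
2. We have $j_{\lambda,\mu}(v)=v^c\,a_{\lambda,\hat\mu}(v^{-1})$, where $c$ is the $p$-adic valuation of $\operatorname{rk}\Delta(\sigma)/\operatorname{rk}\Delta(\lambda)$.

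*Proof.* (1) Since $\mu_1\in\overline C$, the module $S=\Delta(\sigma)$ has simple reduction $\mathrm{St}_q\otimes L(\mu_1)^{[q]}$. Here $[q]$ denotes the twist by the $q$-power Frobenius. So $S$ is tilting, and $T=T(\hat\mu)$ is a summand of $S\otimes V$, where $V=T((q-1)\rho+w_0\mu_0)$.

Let $\Pi$ be the saturated set of dominant $\nu$ with
$$\langle\nu,\theta^\vee\rangle<q(p-h+2)+(q-1)(h-1).$$
It contains $\sigma$, and it contains the dominant weights of $M\otimes V^*$ for every module $M$ as in (1).

The Steinberg module is projective and injective over the Frobenius kernel. Hence $\operatorname{Ext}^1(S_k,L(\nu))$ vanishes unless $\nu=(q-1)\rho+q\nu_1$, in which case it equals $\operatorname{Ext}^1(L(\mu_1),L(\nu_1))$. For $\nu\in\Pi$ we have $\nu_1\in\overline C$, so this vanishes too.

Thus $S_k$ forms a simple block of the generalised Schur algebra of $\Pi$. Its idempotent lifts to $\mathcal O$, with block $\operatorname{End}_{\mathcal O}(S)$. So, functorially in $M$,
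$$M\otimes V^*=(S\otimes U)\oplus(\text{other blocks})\tag{2.2}$$
for an $\mathcal O$-module $U$. This proves exactness.

By Donkin's theorem, $T_k\cong Q\otimes L(\mu_1)^{[q]}$, where $Q$ restricts to the projective cover of $L(\mu_0)$ over the Frobenius kernel [Ja, II.11.11, E.9]. So the head of $T_k$ is $L(\mu)$.

(2) Take $M=\Delta(\lambda)$. Let $f:M\to S\otimes V$ and $g:S\otimes V\to M$ have adjoints $f':M\otimes V^*\to S$ and $g':S\to M\otimes V^*$. Then $\operatorname{tr}(gf)=\operatorname{tr}(f'g')$. Both composites are scalars, so
$$gf=\frac{\operatorname{rk}S}{\operatorname{rk}M}\,f'g'.$$
By (2.2), the pairing $(f',g')\mapsto f'g'$ is perfect. Passing to the summand $T$, the composition pairing
$$\operatorname{Hom}(\Delta(\lambda),T)\times\operatorname{Hom}(T,\Delta(\lambda))\to\mathcal O$$
is $p^c$ times a perfect pairing.

Its matrix is the product of the matrices of (1.1) and of $\operatorname{Hom}(T,\varphi)$. If the first has elementary divisors $p^{e_i}$, the second therefore has elementary divisors $p^{c-e_i}$. Now apply (2.1) and part (1). ∎

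## 3. Tilting modules and the specialisation $\hbar=p$

Fix an auxiliary prime $p'\ne p$, and assume that $\mathcal O$ contains the $p'$-th roots of unity. Let $H$ be the adjoint group over $\overline{\mathbb F}_{p'}$ dual to $G$, and let $\mathrm{Gr}=H((\varpi))/H[[\varpi]]$. We use constructible étale complexes with $\mathcal O$-coefficients and finite-dimensional support, and we trivialise Tate twists.

Let $I_u\subset H[[\varpi]]$ be the preimage of the positive unipotent subgroup. Its orbits on $\mathrm{Gr}$ are the affine spaces $Y_\lambda=I_u\varpi^{\lambda+\rho}$. The orbit $Y_\lambda$ carries a rank one Iwahori–Whittaker local system $\mathcal L_\lambda$ exactly when $\lambda$ is dominant. This local system is pulled back from an Artin–Schreier sheaf and is equivariant for the loop rotation group $\mathbb G_m$. We use two theorems.

* **Iwahori–Whittaker model** ([MV], [BGMRR]; both allow integral coefficients). Geometric Satake, followed by convolution with the standard sheaf on $Y_0$, is an equivalence $\Psi$ from finitely generated $G_{\mathcal O}$-modules to Iwahori–Whittaker perverse sheaves. It sends $\Delta(\lambda)$ and $\nabla(\lambda)$ to the $!$- and $*$-extensions of $\mathcal L_\lambda[\dim Y_\lambda]$.
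* **Fixed points** [RW2, §4]. Put $t=\varpi^p$. The fixed locus $i:Z=\mathrm{Gr}^{\mu_p}\hookrightarrow\mathrm{Gr}$ is a disjoint union of partial affine flag varieties of $H((t))$, one for each dot orbit of $W$. The affine spaces $Z_\lambda=Y_\lambda\cap Z$ are the orbits of the corresponding pro-unipotent Iwahori subgroup.

Loop rotation acts on $Z$ through $\overline{\mathbb G}_m=\mathbb G_m/\mu_p$, which rotates $t$. The equivariant cohomology rings of a point are $\mathcal O[u]$ for $\mathbb G_m$ and $\mathcal O[\hbar]$ for $\overline{\mathbb G}_m$. They are related by
$$\hbar=pu .$$

Call an equivariant complex *$*$-even* if its $*$-restriction to each orbit is a sum of even shifts of $\mathcal L_\lambda$, and is zero for non-dominant $\lambda$. Define *$!$-even* similarly. *Even* means both, and a *parity complex* is a shift of an even complex.

The graded endomorphism ring of $\mathcal L_\lambda$ is even. Induction on strata therefore gives the following, as in [JMW, §2].

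**(P)** If $F$ is $*$-even and $F'$ is $!$-even, then $\operatorname{Hom}^\bullet(F,F')$ is filtered by the even free modules $\operatorname{Hom}^\bullet(j_\lambda^*F,j_\lambda^!F')$, where $j_\lambda$ is the inclusion of an orbit. Restriction of morphisms to an open union of orbits is surjective.

In $D^b_{\overline{\mathbb G}_m}(Z)$, let $\Delta_\lambda,\nabla_\lambda$ be the $!$- and $*$-extensions of $\mathcal L_\lambda[\dim Z_\lambda]$. Let $E_\lambda$ be its unique indecomposable parity extension to $\overline Z_\lambda$. It exists by the Bott–Samelson construction recalled in §4, followed by push-forward to the partial flag variety. Every parity complex is a sum of shifts of the $E_\lambda$. The *local pairing* of a parity complex $F$ is
$$\beta_\lambda(F):\operatorname{Hom}^\bullet(\Delta_\lambda,F)\times\operatorname{Hom}^\bullet(F,\nabla_\lambda)\to\operatorname{Hom}^\bullet(\Delta_\lambda,\nabla_\lambda)=\mathcal O[\hbar].$$

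**Theorem 3.1.** For every $p$ there are isomorphisms
$$\operatorname{Hom}_G(T(\lambda),T(\mu))\cong\operatorname{Hom}^\bullet(E_\lambda,E_\mu)/(\hbar-p).$$
The same holds with the sources replaced by $\Delta(\lambda),\Delta_\lambda$, or the targets by $\nabla(\mu),\nabla_\mu$, or both. These isomorphisms respect composition. In particular, (1.1) is isomorphic to $\beta_\lambda(E_\mu)|_{\hbar=p}$.

*Proof. Step 1: equivariance.* Satake sheaves are canonically loop-equivariant [MV, Proposition 2.2], so $\Psi$ lifts to $\mathbb G_m$-equivariant sheaves. Suppose $M$ has a Weyl filtration and $M'$ has a good filtration. Then the non-equivariant $\operatorname{Hom}^\bullet(\Psi M,\Psi M')$ is concentrated in degree zero. Therefore
$$\operatorname{Hom}^\bullet_{\mathbb G_m}(\Psi M,\Psi M')=\operatorname{Hom}_G(M,M')[u].\tag{3.1}$$
For dominant $\lambda$, the parity of $\dim Y_\lambda=\langle\lambda+\rho,2\rho^\vee\rangle$ is constant on each component of $\mathrm{Gr}$. The two filtrations of $T(\lambda)$ thus show that $\Psi T(\lambda)[-\dim Y_\lambda]$ is even.

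*Step 2: localisation.* Embed a projective $\mathbb G_m$-stable subvariety $Y\subset\mathrm{Gr}$ equivariantly in a projective space. Then $Y\setminus Z$ is covered by finitely many open sets, on each of which two coordinates are nonzero whose weights differ by some $m$ prime to $p$. On such a set, the ratio of these coordinates shows that $mu=0$, hence $u=0$. So a power of $u$ kills every equivariant complex on $Y\setminus Z$.

Pass to the *localised categories*, whose morphisms are the degree zero parts of $\operatorname{Hom}^\bullet_{\mathbb G_m}[u^{-1}]$. There $[2]\cong\mathrm{id}$. The two open–closed triangles show that, after localisation, $i^*$ is fully faithful and $i^!\to i^*$ is an isomorphism.

Put $M_\lambda=i^*\Psi T(\lambda)[-\dim Y_\lambda]$. In the localised categories, its $*$-restrictions to orbits are sums of copies of the $\mathcal L_\nu$. So are its $!$-restrictions, because $i^*\cong i^!$ and $Z_\nu$ is smooth. Thus (P) applies to $M_\lambda$ after localisation.

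By base change, $i^*\Psi\Delta(\lambda)[-\dim Y_\lambda]=j_{\lambda!}\mathcal L_\lambda$. Using $i^!$, we also get $i^*\Psi\nabla(\lambda)[-\dim Y_\lambda]\cong j_{\lambda*}\mathcal L_\lambda$ after localisation. By (3.1), localised morphisms between these objects are the spaces of $G$-homomorphisms in the statement. In particular $M_\lambda$ has a local endomorphism ring.

*Step 3: identification.* Let $F$ be $*$-even and $F'$ be $!$-even in $D^b_{\overline{\mathbb G}_m}(Z)$. By (P),
$$\operatorname{Hom}^\bullet_{\mathbb G_m}(F,F')=\operatorname{Hom}^\bullet_{\overline{\mathbb G}_m}(F,F')\otimes_{\mathcal O[\hbar]}\mathcal O[u].$$
For an even module, inverting $u$ and taking degree zero amounts to setting $u=1$. So the localised morphism space is $\operatorname{Hom}^\bullet_{\overline{\mathbb G}_m}(F,F')/(\hbar-p)$.

It remains to identify $M_\lambda$ with $E'_\lambda=E_\lambda[-\dim Z_\lambda]$. The localised endomorphism ring of $E'_\lambda$ is finite over $\mathcal O$, and its reduction is $\operatorname{End}^\bullet(E_\lambda)/(p,\hbar)$. This is a finite-dimensional $\mathbb Z$-graded algebra whose degree zero part is local, so it is local. Hence $E'_\lambda$ also has a local endomorphism ring.

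Both objects are supported on $\overline Y_\lambda\cap Z$ and restrict to $\mathcal L_\lambda$ on its open subset $Z_\lambda$. By (P), the identity of $\mathcal L_\lambda$ extends to maps in both directions. Each composite lies in a local ring and restricts to $1$, so it is invertible. ∎

This proves Theorem B(1), since any two dominant weights lie in some $\Omega_q$.

## 4. Hard Lefschetz

Let $I\subset H[[t]]$ be the Iwahori subgroup of the *negative* Borel subgroup, and let $\mathrm{Fl}$ be the neutral component of $H((t))/I$. The orbits carrying Iwahori–Whittaker local systems are the $Z_x$ with $x\in W^+$, and $\dim Z_x=N+\ell(x)$. For $p\ge h$, $\mathrm{Fl}$ is the component of $Z$ through $\varpi^\rho$, and $Z_x=Z_{x\cdot0}$. We write $\Delta_x,\nabla_x,E_x,\beta_x$ accordingly.

The Hecke category $D^b_{I\rtimes\overline{\mathbb G}_m}(\mathrm{Fl})$ acts on the right by convolution. Let $\delta_x^!,\delta_x^*$ be its standard and costandard objects. We write $\varphi_x$ for both canonical maps $\delta_x^!\to\delta_x^*$ and $\Delta_x\to\nabla_x$. Let $B(\underline w)=B_{s_1}\star\dots\star B_{s_m}$ be the Bott–Samelson complex of a word $\underline w$.

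Let $R$ be the equivariant cohomology of a point for $I\rtimes\overline{\mathbb G}_m$, so that $\operatorname{Hom}^\bullet(\delta_x^!,\delta_x^*)=R\varphi_x$. Let $\varepsilon:R\to\mathcal O[\hbar]$ be restriction to $\overline{\mathbb G}_m$. We use the following standard facts; see [AB] and [RW1, Part III].

**(H1)** We have $\Delta_e=\nabla_e$. For $x\in W^+$, $\Delta_e\star\delta_x^!=\Delta_x$ and $\nabla_e\star\delta_x^*=\nabla_x$. If lengths add, then $\delta_x^?\star\delta_y^?=\delta_{xy}^?$ for $?\in\{!,*\}$. These identifications respect the canonical maps. The functor $\Delta_e\star-$ is linear over $\varepsilon$.

**(H2)** The object $B_s$ is self-dual for convolution, and $\delta_x^?\star B_s$ is an extension, in some order, of $\delta_{xs}^?$ and $\delta_x^?[\pm1]$. If $x\in W^+$ and $xs\notin W^+$, then $\Delta_x\star B_s=\nabla_x\star B_s=0$. Consequently $E(\underline w)=\Delta_e\star B(\underline w)$ is a parity complex.

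**(H3)** Over $K$, the indecomposable parity complexes are the shifts of the intermediate extensions $\mathrm{IC}_y$. Both $\operatorname{Hom}^\bullet(\Delta_x,\mathrm{IC}_y)$ and $\operatorname{Hom}^\bullet(\mathrm{IC}_y,\nabla_x)$ are free of graded rank $n_{x,y}$. This is the usual consequence of (H2) and the decomposition theorem for the pure complexes $E(\underline w)\otimes K$.

**Proposition 4.1.** The pairing $\beta_x(\mathrm{IC}_y)$ is nondegenerate. Its elementary divisors over $K[\hbar]$ are powers $\hbar^{e_i}$ with $\sum_i v^{e_i}=n_{x,y}$.

*Proof.* We may assume $x<y$. Since $x\in W^+$, the orbit $Z_x$ is open in the $H[[t]]$-orbit of $x$. The usual Kazhdan–Lusztig transversal slice therefore involves only root subgroups with a negative power of $t$.

Thus $x$ has a neighbourhood $Z_x\times S$ in $\overline Z_y$, where $S$ is affine and is contracted to a point $o$ by loop rotation or its inverse. On this neighbourhood $\mathrm{IC}_y=\mathcal L_x[\dim Z_x]\boxtimes F$, with $F$ equivariant and perverse. It is pure, because the Artin–Schreier sheaf is pure.

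The pairing corresponds to the natural map $M^!\to M^*$ from the equivariant costalk of $F$ at $o$ to its equivariant stalk. By (H3), $M^!$ is free and lives in positive degrees. Also $M^*$ is free of graded rank $n_{x,y}(v^{-1})$, so it is generated in negative degrees. By contraction, $M^*=H^\bullet_{\overline{\mathbb G}_m}(S,F)$. The third term of the long exact sequence is therefore
$$Q=H^\bullet_{\overline{\mathbb G}_m}(S\setminus o,F).$$

Choose homogeneous coordinates on $S$ and raise them to powers of a common weight $m$. This gives a finite equivariant map $S\to\mathbb A^n$ under which only $o$ maps to $0$. Push $F$ forward, take the $\mu_m$-invariant summand, and descend it from $\mathbb A^n\setminus0$. We obtain a pure perverse sheaf $\overline F$ on $\mathbb P^{n-1}$ with $Q^i=H^{i+1}(\mathbb P^{n-1},\overline F)$. Here $\hbar$ acts as a nonzero multiple of the hyperplane class.

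By hard Lefschetz [BBD, 5.4.10], $Q$ is a sum of modules $K[\hbar]/(\hbar^e)$, each generated in degree $-e$. As $Q$ is torsion, the sequence $0\to M^!\to M^*\to Q\to0$ is exact. For degree reasons $M^!\subset\hbar M^*$, so $Q/\hbar Q=M^*/\hbar M^*$. Counting generators in each degree proves the claim. ∎

Call a parity complex $F$ over $\mathcal O$ **split** if each $\beta_x(F)$ satisfies the following equivalent conditions.

1. In suitable homogeneous bases, its matrix is diagonal with powers of $\hbar$ as entries.
2. The cokernel of its matrix is a sum of shifts of modules $\mathcal O[\hbar]/(\hbar^e)$.
3. For each $i$, among its nonzero $i\times i$ minors of least degree, one has a unit coefficient.

Every minor is a monomial in $\hbar$, so (3) says that each determinantal ideal is generated by a power of $\hbar$. This gives (1)⇒(2)⇒(3). Under (3), some entry divides all the others, so elimination and induction give (1). By (2) and the Krull–Schmidt theorem for graded modules, summands of split complexes are split.

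**Lemma 4.2.** Let $p\ge h$. If $E_y$ is split, then $E_y\otimes K=\mathrm{IC}_y$ and $a_{x\cdot0,\,y\cdot0}=n_{x,y}$ for all $x$.

*Proof.* Let $x\ne y$. Suppose $\beta_x(E_y)$ took a unit value on homogeneous elements. By (P) they would extend to maps $E_x\to E_y[m]\to E_x$ with invertible composite, which is impossible.

Since $E_y$ is split, it follows that $\beta_x(E_y)\equiv0\pmod\hbar$. Hence no shift of $\mathrm{IC}_x$ is a summand of $E_y\otimes K$, and $E_y\otimes K=\mathrm{IC}_y$ by (H3). Proposition 4.1 now gives the diagonal entries $\hbar^{e_i}$. Put $\hbar=p$ and apply Theorem 3.1. ∎

## 5. Splitting for large $p$

From now on $p'$ is fixed and $p$ varies.

**Proposition 5.1.** For fixed $y$, the complex $E_y$ is split for all but finitely many $p$.

*Proof.* It suffices to treat $E(\underline w)$ for a fixed word $\underline w$. We claim that, for $x\in W^+$, the functor $\Delta_e\star-$ induces surjections
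$$\operatorname{Hom}^\bullet(\delta_x^!,B(\underline w))\to\operatorname{Hom}^\bullet(\Delta_x,E(\underline w)),$$
$$\operatorname{Hom}^\bullet(B(\underline w),\delta_x^*)\to\operatorname{Hom}^\bullet(E(\underline w),\nabla_x).$$
This is clear for the empty word. Otherwise, move the last factor $B_s$ to the other argument by duality. If $xs\notin W^+$, the targets vanish. If $xs\in W^+$, then (H2) and parity give compatible short exact sequences on the two sides. Their outer terms belong to $x$, $xs$ and the shorter word. The claim follows by induction.

So the determinantal ideals of $\beta_x(E(\underline w))$ are obtained by applying $\varepsilon$ to those of the pairing
$$\operatorname{Hom}^\bullet(\delta_x^!,B(\underline w))\times\operatorname{Hom}^\bullet(B(\underline w),\delta_x^*)\to R.$$
Let $\pi$ be the Bott–Samelson map. Up to shift, both factors are the torus-equivariant Borel–Moore homology of $\pi^{-1}(x)$. The pairing is the intersection form inside the smooth preimage of a transversal slice. This is [JMW, §3], applied to finite-dimensional approximations of the Borel construction.

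The fibre $\pi^{-1}(x)$ has a torus-stable affine paving, and the closures of the cells give a basis. Their intersection numbers are defined in equivariant Chow theory [EG]. They are thus integral polynomials in characters, independent of $p$.

Applying $\varepsilon$ gives a homogeneous matrix over $\mathbb Z[\hbar]$ that is independent of $p$. Only finitely many $x$ occur. Condition (3) holds once $p$ divides none of the nonzero coefficients of the minors of these matrices. ∎

**Proposition 5.2.** The number of $y\in W^+$ with $y\cdot0\in\Omega_p$ for which $E_y$ is not split is $O(p^{r-1})$.

*Proof. Step 1: finitely many families.* Use the undilated affine action, with fundamental alcove $A_0$. Each dominant alcove $yA_0$ lies in a unique box
$$\eta+\{\xi:0<\langle\xi,\alpha^\vee\rangle<1\text{ for all simple }\alpha\},$$
with $\eta$ a dominant weight. If $y\cdot0\in\Omega_p$, then $\langle\eta,\theta^\vee\rangle<p$. Only $O(p^{r-1})$ such $\eta$ lie within a bounded distance of a chamber wall, and we discard these.

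Define $x_\eta\in W^+$ by $x_\eta A_0=\eta-A_0$. The alcoves around $\eta$ correspond to the coset $x_\eta W_P$, for a special parahoric subgroup $P$ depending only on $\eta$ modulo $\mathbb Z\Phi$. Let $w_P$ be the longest element of $W_P$. Then $y=x_\eta w_Pw$, where lengths add and $w$ belongs to a finite set independent of $p$.

Fix the class of $\eta$ and a reduced word for $w$. Put $B=B_P\star B(\underline w)$, where $B_P$ is the constant perverse sheaf on $P/I$.

The partial flag variety of $P$ is a component of the affine Grassmannian of $H((t))$. The projection $\pi_P$ maps $Z_{x_\eta}$ isomorphically onto the orbit of $t^\eta$. Since $\eta-\rho\in C$, we have $\Delta(\eta-\rho)=\nabla(\eta-\rho)$. By the Iwahori–Whittaker model, $\pi_{P*}\varphi_{x_\eta}$ is an isomorphism. As $-\star B_P=\pi_P^*\pi_{P*}[N]$, the map
$$\varphi_{x_\eta}\star B:\Delta_{x_\eta}\star B\longrightarrow\nabla_{x_\eta}\star B\tag{5.1}$$
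is an isomorphism. Call this object $F_\eta$. The left side has parity stalks and the right side has parity costalks, so $F_\eta$ is a parity complex. Since lengths add, $E_y$ is a summand. It suffices to show that $F_\eta$ is split for all but $O(p^{r-1})$ values of $\eta$.

*Step 2: polynomial dependence.* Fix $\eta_0$ in the given class, independent of $p$ and far from the chamber walls. Put $x_0=x_{\eta_0}$ and $F^?=\delta_{x_0}^?\star B$. Then $F^?$ is an iterated extension of objects $\delta_z^?[m]$, where $z$ lies in a fixed finite set $\Sigma\subset W^+$ and $m+\ell(z)$ has constant parity.

We may assume $\eta=\eta_0+\gamma$ with $\gamma\in\mathbb Z\Phi$ dominant. Let $\tau\in W$ be translation by $\gamma$. Then $x_\eta=\tau x_0$, and $\ell(\tau z)=\ell(\tau)+\ell(z)$ for all $z\in W^+$. So
$$F_\eta=\Delta_\tau\star F^!\cong\nabla_\tau\star F^*.$$
Only the local pairings at $\tau z$, for $z\in\Sigma$, have nonzero rank.

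Convolution with $\varphi_\tau$ is linear over $\varepsilon_\gamma=\varepsilon\circ\tau:R\to\mathcal O[\hbar]$. This homomorphism fixes $\hbar$ and sends a character $\chi$ of the torus of $H$ to $\pm\langle\gamma,\chi\rangle\hbar$, with a fixed sign.

Choose homogeneous $R$-bases $f_a$ of $\operatorname{Hom}^\bullet(\delta_z^!,F^*)$ and $g_b$ of $\operatorname{Hom}^\bullet(F^!,\delta_z^*)$. Then the $\varphi_\tau\star f_a$ and the $\varphi_\tau\star g_b$ are bases of the two factors of $\beta_{\tau z}(F_\eta)$. For a single costandard, respectively standard, object this is (H1). The general case follows from the short exact sequences given by parity.

For a simple reflection $s$, the cone of $\varphi_s$ is a shift of the cone of $\alpha_s$ on the base point, so it is killed by $\alpha_s$. Hence $\alpha_s\cdot\mathrm{id}_{\delta_s^*}$ factors through $\varphi_s$. Convolving along a reduced word gives a map
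$$\psi:\delta_{x_0}^*\to\delta_{x_0}^![2\ell(x_0)]\quad\text{with}\quad\varphi_{x_0}\psi=\kappa,$$
where $\kappa\in R$ is the product of the left inversion roots of $x_0$.

The element $\tau$ sends these roots to left inversions of $\tau x_0\in W^+$, and none of those is a finite root. So $\varepsilon_\gamma(\kappa)=c(\gamma)\hbar^{\ell(x_0)}$, where $c(\gamma)$ is a nonzero integer independent of $p$.

Write $g_b\circ(\psi\star B)\circ f_a=\xi_{ab}\varphi_z$ with $\xi_{ab}\in R$. The map (5.1), composed with $\Delta_\tau\star((\psi\star B)f_a)$, equals $\varepsilon_\gamma(\kappa)(\varphi_\tau\star f_a)$. Therefore
$$\varepsilon_\gamma(\kappa)\cdot\beta_{\tau z}(\varphi_\tau\star f_a,\ \varphi_\tau\star g_b)=\varepsilon_\gamma(\xi_{ab}).$$
It follows that each $i\times i$ minor of $\beta_{\tau z}(F_\eta)$ satisfies
$$c(\gamma)^i\cdot\text{minor}=\Theta(\gamma)\,\hbar^d.\tag{5.2}$$
Here $d$ is independent of $\gamma$, and $\Theta$ is a polynomial over $\mathcal O$ whose degree is bounded independently of $p$.

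*Step 3: counting.* Fix $z$ and $i$. Let $e(\gamma)$ be the least $\hbar$-degree of a nonzero $i\times i$ minor. It is defined as soon as $p>\langle\eta_0+\gamma,\theta^\vee\rangle$. By (H3) and Proposition 4.1 it is determined by the graded ranks of the stalks of $F_{\eta_0+\gamma}$, so it does not depend on $p$.

Choose a dominant $\gamma_0\in\mathbb Z\Phi$ minimising $e$. For large $p$, the integer $c(\gamma_0)$ is a unit, and $F_{\eta_0+\gamma_0}$ is split by Proposition 5.1. So some minor has $d=e(\gamma_0)$ and $\Theta(\gamma_0)\in\mathcal O^\times$. In particular $\Theta$ is nonzero modulo $p$.

Whenever $\Theta(\gamma)$ is a unit, (5.2) shows that this minor has a unit coefficient at $\gamma$. It has least degree, by the choice of $\gamma_0$. So condition (3) holds for this $z$ and $i$.

The coordinates $\langle\gamma,\alpha^\vee\rangle$, for $\alpha$ simple, lie in $[0,p)$. A nonzero polynomial of bounded degree has $O(p^{r-1})$ zeros in $\mathbb F_p^r$. Summing over the finitely many choices of class, word, $z$ and $i$ completes the proof. ∎

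Together with Lemma 4.2, these two propositions prove Theorem B(2).

## 6. Proof of Theorem A(1) and A(2)

In this section we abbreviate the weight $y\cdot0$ to $y$. Define $\hat y\in W^+$ as in §2, with $q=p$. Soergel's inversion formula [So1, Theorem 5.1] states that
$$d_{x,y}(v)=v^Nn_{x,\hat y}(v^{-1}).\tag{6.1}$$

Take $p\ge 2h-2$ large enough for Lusztig's formula to hold in the Jantzen region. In that region, $\sum_i\dim\operatorname{Ext}^i(L(z),\nabla_k(y))v^i=m_{y,z}$; see [A2], [CPS] or [Ja, II.C]. If $z\cdot0\not<y\cdot0$, then $\operatorname{Ext}^1(L(z),L(y))$ embeds in $\operatorname{Ext}^1(L(z),\nabla_k(y))$. The linear coefficients of $m_{y,z}$ and $d_{z,y}$ agree. By contravariant duality,
$$\dim\operatorname{Ext}^1(L(y),L(z))\le c_{y,z},\tag{6.2}$$
where $c_{y,z}$ is the coefficient of $v$ in $d_{y,z}+d_{z,y}$. In particular this group vanishes if $\ell(y)\equiv\ell(z)\pmod2$.

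The weight $\hat y\cdot0-y\cdot0$ has size $O(p)$. So there is $D\ge1$, depending only on $\Phi$, such that $y\cdot0\le x\cdot0\le\hat y\cdot0$ forces $x,y,\hat y$ to lie within gallery distance $D$ of each other.

Call $x\in W^+$ **good** if every $y\in W^+$ within distance $5D$ of $x$ lies in the Jantzen region and has $E_y$ split.

**Proposition 6.1.** If $x$ is good, then (J1)–(J3) hold for $x\cdot0$.

*Proof of (J2) and (J1).* By Proposition 2.2 and (6.1), both $j_{x,y}$ and $d_{x,y}$ vanish unless $y\cdot0\le x\cdot0\le\hat y\cdot0$. For such $y$, the complex $E_{\hat y}$ is split and $\hat y$ lies in the Jantzen region. Weyl's dimension formula then gives $c=N$ in Proposition 2.2. By Lemma 4.2,
$$j_{x,y}(v)=v^Na_{x,\hat y}(v^{-1})=v^Nn_{x,\hat y}(v^{-1})=d_{x,y}(v).$$
This is (J2). All composition factors $L(y)$ of a given layer have $\ell(y)$ of the same parity, so (6.2) gives (J1).

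*Proof of (J3).* Let $\Gamma_0$ index the composition factors of $\Delta_k(x)$ and of its dominant neighbours $\Delta_k(xs)$. Let $\Gamma$ index the composition factors of all $T_k(\hat y)$ with $y\in\Gamma_0$. The elements of $\Gamma$ lie within distance $4D$ of $x$. So, for $y\in\Gamma$, the complex $E_{\hat y}$ is split, and $T_k(\hat y)$ is the projective cover of $L(y)$ among modules with dominant weights in $\Omega_p$.

Put $T_\Gamma=\bigoplus_{y\in\Gamma}T_k(\hat y)$ and $A=\operatorname{End}(T_\Gamma)$. Reduce Theorem 3.1 modulo $p$. Since the ideal $(p,\hbar)$ is homogeneous, this grades $A$ and the $A$-modules $M_z=\operatorname{Hom}(T_\Gamma,\nabla_k(z))$. By (P), (H3) and Lemma 4.2:

* $\operatorname{Hom}(T_k(\hat y),T_k(\hat y'))$ has graded dimension $\sum_zn_{z,\hat y}\,n_{z,\hat y'}$. Hence $A$ is non-negatively graded, with $A_0=k^\Gamma$.
* The $y$-component of $M_z$ has graded dimension $n_{z,\hat y}=v^Nd_{z,y}(v^{-1})$.

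For $z\in\Gamma_0$, all composition factors of $\nabla_k(z)$ are indexed by $\Gamma$. So $M_z$ has the same submodule lattice as $\nabla_k(z)$. Its socle is therefore simple, and equals its top degree part, in degree $N$.

No nonzero element of degree $N-1$ lies in the socle, so none is killed by $A_1$. For $y<z$ in $\Gamma_0$, the $y$-component of $M_z$ in that degree has dimension $c_{y,z}$. Hence the degree one maps from $T_k(\hat z)$ to $T_k(\hat y)$ form a space of dimension at least $c_{y,z}$. The same holds in the opposite direction, by the symmetry of the graded dimensions.

Let $A'$ be the quotient of $A$ by the ideal generated by the idempotents of $\Gamma\setminus\Gamma_0$. By the choice of $\Gamma$, its modules are exactly the $G$-modules with composition factors indexed by $\Gamma_0$. Between vertices of $\Gamma_0$, it has the same degree one part as $A$.

By (6.2), these degree one elements account for all of $\operatorname{rad}A'/\operatorname{rad}^2A'$. So $A'$ is generated in degrees $0$ and $1$. For a graded module with simple socle over such an algebra, the socle and degree filtrations coincide [BGS, Proposition 2.4.1].

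Apply this to $M_x$ and dualise. The radical layers of $\Delta_k(x)$ are then given by the $d_{x,y}$, in agreement with [PS]. By (J1), $\operatorname{rad}^i\subset J^i$. By (J2), the two modules have the same length. Thus $J^i=\operatorname{rad}^i$. The arguments so far apply equally to the neighbours $xs$, since the elements $\hat y$ that they require lie in the same range.

Finally, let $x<xs\in W^+$. Since $d_{xs,x}=v$ and $M_x$ has simple socle, $\operatorname{Hom}(M_{xs},M_x)$ has dimension at most one. A nonzero element is therefore homogeneous. Its degree is one, as one sees on the $x$-component. It is thus strict for the degree filtrations, shifted by one. Dualising gives $f(J^i)=\operatorname{im}f\cap J^{i+1}$. ∎

Theorem A(1) involves a finite set of elements $x$ that is independent of $p$. They are all good for large $p$, by Proposition 5.1. Now apply Proposition 6.1 and Lemma 2.1.

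For Theorem A(2), only $O(p^{r-1})$ dominant alcoves lie within a bounded distance of the upper boundary of the Jantzen region. With Proposition 5.2, this shows that only $O(p^{r-1})$ of the relevant alcoves fail to be good. Each has $O(p^r)$ weights in its upper closure. The Jantzen region contains at least a positive constant times $p^{2r}$ weights. This proves A(2). ∎

## 7. Proof of Theorem A(3)

Let $G=SL_4$. Choose positive integers $a',b',c'$ with
$$a'+2b'+c'=p.$$
In the basis of fundamental weights, put
$$\lambda=(a,b,c)=(pa'-1,\ pb',\ pc'-1).$$
We show that the layer $J^2/J^3$ of $\Delta_k(\lambda)$ is not semisimple. Let $v_\lambda$ be the highest weight vector, let $f_i$ be the Chevalley generators, and put $\theta=\alpha_1+\alpha_2+\alpha_3$.

**The weight $\lambda-\theta$.** This weight space of $\Delta(\lambda)$ is spanned over $\mathcal O$ by
$$m_1=f_2f_1f_3v_\lambda,\quad m_2=f_3f_2f_1v_\lambda,\quad m_3=f_1f_2f_3v_\lambda,\quad m_4=f_3f_1f_2v_\lambda.$$
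The contravariant form has Gram matrix
$$\begin{pmatrix}
ac(b+2)&ac(b+1)&ac(b+1)&abc\\
ac(b+1)&a(b+1)(c+1)&abc&ab(c+1)\\
ac(b+1)&abc&(a+1)(b+1)c&(a+1)bc\\
abc&ab(c+1)&(a+1)bc&(a+1)b(c+1)
\end{pmatrix}.$$
Its determinant is
$$a^2c^2\,b\,(a+b+1)(b+c+1)(a+b+c+2).$$
This has valuation $4$, because $a'+b'+c'<p$. In particular the $m_i$ form a basis.

Put $n=m_2-m_3$. The form is unimodular on the span of $m_1,m_2$, and both $n$ and $m_4$ pair with that span into $p\mathcal O$. Modulo $p^2$ we have
$$\langle n,n\rangle=a(c+1)+c(a+1)+b(a+c)\equiv-p(a'+2b'+c')\equiv0,$$
$$\langle n,m_4\rangle=b(a-c)\equiv0,\qquad\langle m_4,m_4\rangle\equiv0.$$
So the form on the orthogonal complement of $m_1,m_2$ is divisible by $p^2$. The elementary divisors are therefore $1,1,p^2,p^2$. In particular $(J^3)_{\lambda-\theta}=0$.

**The weight $\mu=\lambda-\alpha_1-\alpha_2$.** In the basis $f_2f_1v_\lambda,\ f_1f_2v_\lambda$, the Gram matrix is
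$$\begin{pmatrix}a(b+1)&ab\\ab&(a+1)b\end{pmatrix}.$$
Its first entry is a unit, and its determinant $ab(a+b+1)$ has valuation $2$. So its elementary divisors are $1,p^2$. The reduction $w$ of $f_1f_2v_\lambda$ spans the radical modulo $p$, and hence lies in $J^2\setminus J^3$.

The weights above $\mu$ are $\lambda$, $\lambda-\alpha_1$ and $\lambda-\alpha_2$. Their Gram entries $1,a,b$ have valuation at most one, so they do not occur in $J^2$. Thus $w$ is a highest weight vector of $J^2/J^3$.

**Conclusion.** The vector $f_3w=m_4$ is nonzero in $J^2/J^3$. But $f_3$ kills the highest weight vector of $L(\mu)$, because $\langle\mu,\alpha_3^\vee\rangle=c+1\equiv0\pmod p$. So $w$ generates a highest weight module that is not simple, and (J1) fails.

This also shows that $L(\lambda-\theta)$ occurs in layer $2$. The alcove containing a dominant weight $\nu$ in its upper closure has length
$$\sum_{\alpha>0}\big(\lceil\langle\nu+\rho,\alpha^\vee\rangle/p\rceil-1\big).$$
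These lengths differ by $3$ for $\lambda$ and $\lambda-\theta$. The corresponding $d_{x,y}$ has only odd exponents, so (J2) fails as well.

By Lemma 2.1, both statements fail for every regular weight in the alcove containing $\lambda$ in its upper closure. Since $\langle\lambda+\rho,\theta^\vee\rangle=p(p-b')+1$, that alcove lies in the Jantzen region when $b'\ge3$.

Such triples exist for every $p\ge11$. There are asymptotically $p^2/4$ of them, and they give distinct alcoves. Each alcove contains $\binom{p-1}{3}$ regular weights, while the Jantzen region contains $O(p^6)$ weights. This proves Theorem A(3). ∎
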